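\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Is}{I^{\#}}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\Sg}{\Sigma}
\newcommand{\Spc}{\operatorname{Spin}^c}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}.}
\newcommand{\proofof}[1]{\medskip\noindent\emph{Proof of theorem~\ref{#1}.}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
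\newtheorem{rem}[thm]{Remark}

\title{Spin$^c$ structures in framed instanton homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the framed instanton homology, over $\CC$, of every closed
$3$-manifold splits canonically over its spin$^c$ structures, torsion included,
and that all cobordism maps split accordingly. For a rational homology sphere,
each summand has Euler characteristic one and its dimension does not depend on
the bundle.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Monopole and Heegaard Floer homology are, by construction, direct sums over
spin$^c$ structures. Instanton homology is not. In this paper we build such a
splitting for the framed instanton homology of Kronheimer and
Mrowka~\cite{KM-knot}, with complex coefficients, and for the maps induced by
cobordisms. No condition is put on the Betti numbers or on the torsion of the
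manifolds involved.

All manifolds are smooth, compact and oriented. A \emph{pair} $(Y,w)$ consists
of a closed connected $3$-manifold with a framed base point and a line bundle
$w$, which we write additively. Its framed instanton homology $\Is(Y,w)$ is a
finite dimensional, relatively $\ZZ/4$-graded vector space. A cobordism
$W:Y_0\to Y_1$ between pairs is connected. It carries a framed arc joining the
base points, a homology orientation and a line bundle, again called $w$, which
extends those on the ends. It defines a linear function
$$
 D_W=D_W^w:\Sym^*H_2(W;\CC)\longrightarrow \Hom\big(\Is(Y_0,w),\Is(Y_1,w)\big),
$$
and the usual cobordism map is $\Is(W)=D_W(1)$. We write $Q$ for the intersection
form of $W$.

Two partial substitutes for a spin$^c$ splitting are known. The first is the
splitting of $\Is(Y,w)$ into generalized eigenspaces of the operators attached
to surfaces in $Y$, see~\cite{KM-sut} and~\cite{BS}. It is indexed by
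$\Hom(H_2(Y),\ZZ)$, so it is trivial for a rational homology sphere. Baldwin and
Sivek~\cite[theorem 1.16]{BS} split the maps $\Is(W)$ over $\Hom(H_2(W),\ZZ)$
when $b_1(W)=0$, and this was applied to almost-rational plumbings
in~\cite{ABDS}. The second is due to Li and Ye~\cite{LY1,LY2}, who use auxiliary
knots in $Y$ to obtain a splitting indexed by $H_1(Y)$, with the expected Euler
characteristics. They leave open whether it depends on the choices made. The
problem is to find a canonical splitting which sees torsion and is respected by
cobordisms.

\begin{defn}
\label{def:char}
A homomorphism $K:H_2(W;\ZZ)\to\ZZ$ is {\bf characteristic} if
$K(a)\equiv a^2\pmod 2$ for all $a$. For $\ft\in\Spc(W)$ we write $[\ft]$ for the
characteristic homomorphism defined by $c_1(\ft)$. We call $W$ {\bf torsion-free}
if $H_1(W;\ZZ)$ is torsion-free.
\end{defn}

Every characteristic $K$ has the form $[\ft]$, and $[\ft]=[\ft']$ if and only if
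$\ft-\ft'$ lies in $\Tors H^2(W)=\Hom(\Tors H_1(W),\QQ/\ZZ)$. So $[\ft]$ determines
$\ft$ when $W$ is torsion-free. We first remove the hypothesis $b_1=0$ from the
theorem of Baldwin and Sivek.

\begin{thm}
\label{thm:structure}
For every cobordism $W$ there are finitely many characteristic homomorphisms $K$
and non-zero polynomials $p_K$ on $H_2(W;\CC)$, with values in
$\Hom(\Is(Y_0,w),\Is(Y_1,w))$, such that
$$
 D_W(e^h)=e^{Q(h)/2}\sum_K p_K(h)\,e^{K(h)} .
$$
If $\Sg\subset W$ is a connected closed surface of genus $g\geq1$ with $\Sg^2>0$,
then all these $K$ satisfy
\begin{equation}
\label{eqn:adj}
 |K(\Sg)|+\Sg^2\leq 2g-2 .
\end{equation}
\end{thm}

\begin{defn}
\label{def:basic}
The $K$ in theorem~\ref{thm:structure} are the {\bf basic classes} of $W$. We put
$\Is(W;K)=p_K(0)$ if $K$ is basic, and $\Is(W;K)=0$ otherwise.
\end{defn}

Thus $\Is(W)=\sum_K\Is(W;K)$. For $W=[0,1]\times Y$ the maps $\Is(W;K)$ are the
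projections onto the generalized eigenspaces mentioned above. Our main results
are the following two.

\begin{thm}
\label{thm:main}
There is exactly one way to assign to each pair a splitting
$$
 \Is(Y,w)=\bigoplus_{\fs\in\Spc(Y)}\Is(Y,w;\fs),
$$
with projections $\pi_\fs$, and to each cobordism $W:Y_0\to Y_1$ and
$\ft\in\Spc(W)$ a linear map $\Is(W,\ft):\Is(Y_0,w)\to\Is(Y_1,w)$, so that:
\begin{enumerate}
\item[(a)] $\Is(W,\ft)=\pi_{\ft|Y_1}\,\Is(W,\ft)\,\pi_{\ft|Y_0}$;
\item[(b)] $\sum_{[\ft]=K}\Is(W,\ft)=\Is(W;K)$ for every characteristic $K$;
\item[(c)] if $W=W''\circ W'$, then
$$
 \Is(W'',\ft'')\,\Is(W',\ft')=\sum_{\ft|W'=\ft',\ \ft|W''=\ft''}\Is(W,\ft).
$$
\end{enumerate}
Only finitely many $\Is(W,\ft)$ are non-zero, their sum is $\Is(W)$, and for each
non-zero one $[\ft]$ satisfies~\eqref{eqn:adj}. The summands $\Is(Y,w;\fs)$ are
$\ZZ/2$-graded, they are natural under diffeomorphisms, and conjugate spin$^c$
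structures have isomorphic summands.
\end{thm}

\begin{thm}
\label{thm:euler}
Let $(Y,w)$ be a pair and $\fs\in\Spc(Y)$.
\begin{enumerate}
\item[(a)] The Euler characteristic of $\Is(Y,w;\fs)$ is $1$ if $b_1(Y)=0$, and $0$
if $b_1(Y)>0$.
\item[(b)] If $b_1(Y)=0$, then $\dim\Is(Y,w;\fs)$ does not depend on $w$.
\end{enumerate}
\end{thm}

Here we use the absolute $\ZZ/2$-grading of~\cite{Sca}. So on a rational homology
sphere no summand is zero, and $\dim\Is(Y,w)$ is independent of $w$. The latter
was shown for non-zero surgeries on knots in $S^3$ in~\cite{BS-conc}.

\begin{rem}
Complex coefficients are used throughout. We make no comparison with Heegaard
Floer homology, and we do not prove that the splittings of Li and Ye agree with
ours.
\end{rem}

Our starting point is the method of Mu\~noz~\cite{Mu-basic} for closed
$4$-manifolds which need not have simple type or $b_1=0$. The eigenvalues of the
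Floer homology of $\Sg\times S^1$ give differential equations for the Donaldson
invariants, whose solutions are exponential polynomials with \emph{integral,
characteristic} exponents. Baldwin and Sivek adapted this method to cobordisms
with $b_1=0$. What we add is that this integrality already detects torsion. If
two torsion-free cobordisms meet along $Y$, then basic classes on the two sides
extend to the union only if they induce the same spin$^c$ structure on $Y$. Large
surgeries provide enough torsion-free cobordisms to see all of $\Is(Y,w)$. The
device of killing torsion by auxiliary knots comes from~\cite{LY1,LY2}.

Section~\ref{sec:review} states the known results that we use.
Theorem~\ref{thm:structure} is proved in section~\ref{sec:basic},
theorem~\ref{thm:main} in section~\ref{sec:spinc} and theorem~\ref{thm:euler} in
section~\ref{sec:euler}.

\section{Framed instanton homology revisited}
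\label{sec:review}

We follow \cite[section 7]{KM-sut} and~\cite{BS}; see also~\cite{Don}. A closed,
possibly disconnected, $3$-manifold with a line bundle $w$ is \emph{admissible} if
each component contains a surface on which $w$ has odd degree. Its instanton
homology $I_*(Y)_w$ is finite dimensional and relatively $\ZZ/8$-graded. It is
multiplicative under disjoint union, and up to isomorphism it depends only on $w$
modulo $2$.

A cobordism $W$ between admissible manifolds gives homogeneous maps $D_W(z)$ for
monomials $z\in\Sym^*(H_0(W)\oplus H_2(W))$. Inserting the class $x$ of a point
shifts the degree by $4$, and inserting a surface shifts it by $2$. On a product
cobordism these maps are the operators $\mu(z)$. The composition law is
\begin{equation}
\label{eqn:glue}
 D_{W''\circ W'}(z'z'')=D_{W''}(z'')\,D_{W'}(z').
\end{equation}
Whenever a cobordism is cut into pieces, we choose their homology orientations so
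that no sign appears in~\eqref{eqn:glue}. If the cut is disconnected, we only
need~\eqref{eqn:glue} up to a non-zero constant.

\begin{prop}[{\cite{Mu-ring}, \cite[proposition 7.1]{KM-sut}}]
\label{prop:eigen}
Let $\Sg$ be a connected surface of genus $g\geq1$ and let $w$ be pulled back from
a bundle of odd degree on $\Sg$. The simultaneous eigenvalues of
$(\mu(\Sg),\mu(x))$ on $I_*(\Sg\times S^1)_w$ are $(2r,2)$ and $(2r\sqrt{-1},-2)$,
with $r\in\ZZ$, $|r|\leq g-1$. For $g=1$ this space has dimension two.
\end{prop}

Suppose that $\Sg\subset W$ has $\Sg^2=0$ and $w\cdot\Sg$ odd, and let $R$ be a
polynomial with $R(\mu(\Sg),\mu(x))=0$ on $I_*(\Sg\times S^1)_w$. A class $h$ with
$h\cdot\Sg=0$ comes from the complement of $\Sg$. So cutting along $\Sg\times S^1$
gives
\begin{equation}
\label{eqn:relation}
 D_W\big(R(\Sg,x)\,e^h\big)=0\qquad\text{for } h\cdot\Sg=0 .
\end{equation}
In particular, if $Y$ contains a torus on which $w$ is odd, then $\mu(x)^2=4$ on
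$I_*(Y)_w$. In that case we put $I_+(Y)=\ker(\mu(x)-2)$. It has half the dimension
of $I_*(Y)_w$, because $\mu(x)$ has degree $4$.

For any pair $(Y,w)$, form $Y\#T^3$ at the base point, with a fixed bundle on $T^3$
of degree one on $T^2$. By definition
$$
 \Is(Y,w)=I_+(Y\#T^3).
$$
A cobordism $W$ of pairs is summed with $[0,1]\times T^3$ along its arc. The
function $D_W$ of section~\ref{sec:intro} is obtained by restricting the resulting
maps to $\Is$, where $x$ acts as $2$.

\begin{thm}[{\cite{FS}; for cobordisms see \cite{BS}}]
\label{thm:blowup}
Let $\widetilde W=W\#\CPb$, with exceptional class $E$. For $h\in H_2(W;\CC)$,
\begin{align*}
 D^w_{\widetilde W}(e^{h+tE})&=e^{-t^2/2}\cosh t\cdot D^w_W(e^h),\\
 D^{w+E}_{\widetilde W}(e^{h+tE})&=\pm\, e^{-t^2/2}\sinh t\cdot D^w_W(e^h).
\end{align*}
\end{thm}

This is the general blow-up formula evaluated at $x=2$. It is local near the
exceptional sphere and does not involve $b_1(W)$.

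\begin{thm}[Floer; \cite{BD,Sca}]
\label{thm:triangle}
Let $J$ be a framed knot in a pair $(Y,w)$, and let $Y_0(J)$, $Y_1(J)$ be its
surgeries with coefficients $0$ and $1$. There is an exact triangle
$$
 \cdots\to\Is(Y,w)\to\Is(Y_0(J),w_0)\to\Is(Y_1(J),w_1)\to\Is(Y,w)\to\cdots
$$
whose maps are induced by the $2$-handle cobordisms, with suitable bundles. The sum
of their degrees is odd. The bundles $w_0,w_1$ agree with $w$ modulo $2$ away from
$J$. There are two versions of the triangle, and passing from one to the other
changes each $w_i$ modulo $2$ by the class dual to the core of the surgery.
\end{thm}

\begin{prop}
\label{prop:facts}
The following hold.
\begin{enumerate}
\item[(i)] \cite{Sca} The dimension of $\Is$ is multiplicative under connected sum.
If $b_1(Y)=0$, then $\chi(\Is(Y,w))=|H_1(Y)|$.
\item[(ii)] \cite{BS-conc} The $+1$ and $+2$ surgeries on the positive torus knot
$T_{2,5}$ have $\dim\Is=5$ and $4$ respectively, for the trivial bundle.
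\item[(iii)] \cite[theorem 1.3]{Sca} If $Y$ contains a torus on which $w$ is odd,
then $\dim\Is(Y,w)=2\dim I_+(Y)$.
\item[(iv)] \cite{BD}, \cite[theorem 7.7]{KM-sut} In the situation of {\rm (iii)},
the excision cobordism $Y\sqcup T^3\to Y$ along that torus and $T^2$, and its
reverse, induce isomorphisms between $I_+(Y)\otimes I_+(T^3)$ and $I_+(Y)$.
\item[(v)] \cite[theorem 1.16]{BS} If $b_1(W)=0$ and $\alpha\in H_2(W;\ZZ)$, then
adding the Poincar\'e dual of $\alpha$ to $w$ multiplies $\Is(W;K)$ by
$\pm(-1)^{(K(\alpha)+\alpha^2)/2}$, where the first sign does not depend on $K$.
\end{enumerate}
\end{prop}

\section{Basic classes of cobordisms}
\label{sec:basic}

Fix a cobordism $W$ and consider the formal power series
$$
 F(h)=e^{-Q(h)/2}D_W(e^h).
$$
Write $\partial_\Sg$ for the derivative in the direction of $\Sg$. The relation
\eqref{eqn:relation} only holds on a hyperplane. In~\cite{Mu-basic} this
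restriction is lifted by means of Fukaya--Floer homology. Here we lift it by
blowing up, in the spirit of~\cite{KM-str}.

\begin{lem}
\label{lem:ode}
Let $\Sg\subset W$ be a connected surface of genus $g\geq1$ with $n=\Sg^2\geq1$. Let
$P(y)=\prod_{|r|\leq g-1}(y-2r)^k$, with $k$ large. Then
\begin{equation}
\label{eqn:extreme}
 e^{-h\cdot\Sg}P(\partial_\Sg-n)F\pm e^{h\cdot\Sg}P(\partial_\Sg+n)F=0 .
\end{equation}
If $n\geq2$, then also
\begin{equation}
\label{eqn:ode}
 P(\partial_\Sg-n+2)F=0 .
\end{equation}
\end{lem}

\begin{proof}
Blow up $n$ points of $\Sg$. The proper transform
$\widetilde\Sg=\Sg-E_1-\dots-E_n$ has genus $g$ and square zero. One of the bundles
$w$, $w+E_1$ is odd on it, and we use that one. By theorem~\ref{thm:blowup}, the
series of the blow-up at $\tilde h=h+\sum t_iE_i$ is
$$
 \widetilde F(\tilde h)=2^{-n}\sum_{\epsilon\in\{\pm1\}^n}\pm\, F(h)\,e^{\epsilon\cdot t}.
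$$
By proposition~\ref{prop:eigen} we may take $R=P(\widetilde\Sg)(x+2)^k$
in~\eqref{eqn:relation}, and $x$ acts as $2$. On the hyperplane
$\tilde h\cdot\widetilde\Sg=h\cdot\Sg+\sum t_i=0$ the intersection form is invariant
under translation by $\widetilde\Sg$. Hence $P(\partial_{\widetilde\Sg})\widetilde F$
vanishes there. Now $\partial_{\widetilde\Sg}=\partial_\Sg-\sum\partial/\partial t_i$.
Eliminating $t_n$ we get
$$
 \sum_\epsilon\pm\, e^{-\epsilon_nh\cdot\Sg}\Big(\prod_{i<n}e^{(\epsilon_i-\epsilon_n)t_i}\Big)
 P\Big(\partial_\Sg-\sum_i\epsilon_i\Big)F(h)=0,
$$
where $h,t_1,\dots,t_{n-1}$ are independent variables. Distinct exponentials in
$t_1,\dots,t_{n-1}$ are linearly independent over the power series in $h$. The vector
$(\epsilon_i-\epsilon_n)_{i<n}$ determines $\epsilon$ unless it is zero. The zero vector
comes from $\epsilon=\pm(1,\dots,1)$ and gives~\eqref{eqn:extreme}. For $n\geq2$, an
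$\epsilon$ with exactly one negative entry gives~\eqref{eqn:ode}.
\end{proof}

\proofof{thm:structure}

\step{1} If $b^+(W)>0$, then $F=\sum p_Ke^K$ with all $K$ characteristic.

The classes of square at least $2$ generate $H_2(W;\ZZ)$, since $a=(a+Nb)-Nb$ with
$b^2>0$ and $N$ large. Each of them is represented by a connected surface of positive
genus. Choose a basis of $H_2(W;\CC)$ among them. By~\eqref{eqn:ode}, $F$ satisfies a
non-trivial linear differential equation with constant coefficients in each
coordinate. So $F$ is a finite sum $\sum p_Ke^K$, with $K\in\Hom(H_2(W),\CC)$ and
$p_K$ non-zero polynomials.

Every such equation holds for each term separately. Therefore $P(K(a)-a^2+2)=0$
whenever $a^2\geq2$, and $K(a)$ is an integer congruent to $a^2$ modulo $2$. As
$a\mapsto a^2$ is additive modulo $2$, $K$ is characteristic.

\step{2} The inequality~\eqref{eqn:adj} holds.

The existence of $\Sg$ implies $b^+(W)>0$, so step 1 applies. Let $n=\Sg^2$ and choose
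$K$ with $K(\Sg)$ minimal. In the first term of~\eqref{eqn:extreme}, $K$ contributes an
exponent whose value on $\Sg$ is $K(\Sg)-n$. The exponents in the second term take the
larger values $K'(\Sg)+n$. So the contribution of $K$ vanishes by itself, which gives
$P(K(\Sg)-n)=0$ and $K(\Sg)\geq n-(2g-2)$. In the same way, the maximal value of
$K(\Sg)$ is at most $2g-2-n$.

\step{3} The case $b^+(W)=0$.

As in~\cite{BS}, we compose with a cobordism that creates $b^+$ and loses no
information. Let $B$ be the trace of $+1$ surgery on a copy of $T_{2,5}$ in a ball in
$Y_1$. Consider the triangle for this framed knot, in the version whose bundle is
trivial on the summand given by $+2$ surgery. By proposition~\ref{prop:facts}(i) and
(ii), its terms have dimensions $d$, $5d$ and $4d$. So $\Is(B)$ has rank
$(d+5d-4d)/2=d$ and is injective. Step 1 applies to $B\circ W$, and
$D_{B\circ W}(e^h)=\Is(B)D_W(e^h)$ for $h\in H_2(W;\CC)$. Composing with a left inverse
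of $\Is(B)$ gives the required form for $W$. Its exponents are restrictions of
characteristic classes, so they are characteristic. \hfill$\Box$

\medskip
Take $z'=e^{h'}$ and $z''=e^{h''}$ in~\eqref{eqn:glue}, compare exponentials, and set
$h'=h''=0$. This gives the following.

\begin{cor}
\label{cor:comp}
If $W=W''\circ W'$, then
$$
 \Is(W'';K'')\,\Is(W';K')=\sum_{K|W'=K',\ K|W''=K''}\Is(W;K),
$$
where $K$ runs through the characteristic classes of $W$. \hfill$\Box$
\end{cor}

If $V\subset W$ is a piece of $W$ and $K$ is a class on $W$, we shorten
$\Is(V;K|V)$ to $\Is(V;K)$.

\section{Spin$^c$ structures}
\label{sec:spinc}

Two lemmas contain the main point. The first provides enough torsion-free cobordisms.

\begin{lem}
\label{lem:probes}
For every pair $(Y,w)$ there are torsion-free cobordisms $A$, ending at $(Y,w)$, and
$B$, starting at $(Y,w)$, such that $\Is(A)$ is surjective and $\Is(B)$ is injective.
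If $b_1(Y)=0$, we may take $H_1(A)=H_1(B)=0$.
\end{lem}

\begin{proof}
Let $J\subset Y$ be a framed knot with $p[J]=0$ for some $p\geq1$. Let
$X_n:Y\to Y_n(J)$ be the trace of the surgery with coefficient $n$. The link formed by
$p$ parallel copies of $J$, taken with the fixed framing, bounds a connected surface in
$Y$ of some genus $g_0\geq1$. Cap it off in $X_n$ with $p$ copies of the core of the
handle, any two of which meet in $|n|$ points. Resolving the double points gives a
connected surface $\Sg_n$ with
$$
 2g(\Sg_n)=2g_0+p(p-1)|n|,\qquad \Sg_n^2=p^2n+c,
$$
where $c$ does not depend on $n$. Thus $|\Sg_n^2|-2g(\Sg_n)$ tends to infinity with
$|n|$. By~\eqref{eqn:adj}, $X_n$ has no basic classes for $n\gg0$, whatever the bundle.
The same holds for $-X_n:Y_n(J)\to Y$ when $n\ll0$.

In the triangle for $Y$, $Y_n(J)$, $Y_{n+1}(J)$, the first map is induced by $X_n$ and
the last by $-X_{n+1}$. So, with the bundles of the triangle, $\Is(X_n)$ is injective
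for $n\ll0$ and $\Is(-X_{n+1})$ is surjective for $n\gg0$. Both cobordisms have first
homology $H_1(Y)/[J]$.

For large $|n|$ both ends of $X_n$ have the same rational first homology as $X_n$. So
another knot of finite order in $Y$ still has finite order in $Y_n(J)$, and we can
repeat the construction. Doing so for a set of generators of $\Tors H_1(Y)$ gives $A$
and $B$, with first homology $H_1(Y)/\Tors$.
\end{proof}

\begin{lem}
\label{lem:orth}
Let $A:Y'\to Y$ and $B:Y\to Y''$ be torsion-free, and let $\ft_A\in\Spc(A)$,
$\ft_B\in\Spc(B)$. If $\ft_A|Y\neq\ft_B|Y$, then
$\Is(B;[\ft_B])\,\Is(A;[\ft_A])=0$.
\end{lem}

\begin{proof}
Otherwise corollary~\ref{cor:comp} gives a characteristic class on $B\circ A$ which
restricts to $[\ft_A]$ and $[\ft_B]$. Write it as $[\ft]$. Since $A$ and $B$ are
torsion-free, $\ft|A=\ft_A$ and $\ft|B=\ft_B$. So these agree on $Y$.
\end{proof}

\proofof{thm:main}

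\step{1} The splitting of $\Is(Y,w)$.

Define $\Is(Y,w;\fs)$ to be the sum of the images of all the maps $\Is(A;[\ft])$, where
$A$ is any torsion-free cobordism ending at $(Y,w)$ and $\ft|Y=\fs$. This involves no
choices, so it is natural under diffeomorphisms. By lemma~\ref{lem:probes} these
subspaces span $\Is(Y,w)$.

Suppose that $\sum v_\fs=0$, with $v_\fs\in\Is(Y,w;\fs)$, and take $B$ as in
lemma~\ref{lem:probes}. By lemma~\ref{lem:orth}, $\Is(B;[\ft])$ kills $v_\fs$ when
$\ft|Y\neq\fs$. Applying it to $\sum v_\fs$ shows that it kills the remaining term too.
Summing over $\ft$ gives $\Is(B)v_\fs=0$, so $v_\fs=0$. Hence the sum is direct. Note
also that $\Is(B;[\ft])=\Is(B;[\ft])\,\pi_{\ft|Y}$.

\step{2} Let $V:Y_0\to Y_1$ be any cobordism. If
$\pi_{\fs_1}\Is(V;K)\,\pi_{\fs_0}\neq0$, then there is $\ft\in\Spc(V)$ with $[\ft]=K$,
$\ft|Y_0=\fs_0$ and $\ft|Y_1=\fs_1$.

By step 1 there are torsion-free $A$, $B$ and spin$^c$ structures $\ft_A$, $\ft_B$, with
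$\ft_A|Y_0=\fs_0$ and $\ft_B|Y_1=\fs_1$, such that
$$
 \Is(B;[\ft_B])\,\Is(V;K)\,\Is(A;[\ft_A])\neq0 .
$$
By corollary~\ref{cor:comp}, some spin$^c$ structure on $B\circ V\circ A$ has a class
restricting to $[\ft_A]$, $K$ and $[\ft_B]$. It restricts to $\ft_A$ and $\ft_B$, as in
lemma~\ref{lem:orth}. Its restriction to $V$ is the required $\ft$.

\step{3} Definition of $\Is(W,\ft)$.

The torsion of $H_1(W)$ need not come from the boundary, so we bring it to an interior
hypersurface. A \emph{spine} in $W$ is a finite, possibly empty, $2$-complex
$\Gamma\subset W$ with $H_2(\Gamma)=0$, which misses $Y_1$ and the base arc, meets $Y_0$
in a finite set, and has $Y_0\cup\Gamma$ connected. A regular neighbourhood $C$ of
$Y_0\cup\Gamma$ is a cobordism from $Y_0$ to a connected $3$-manifold $N$, and we write
$W=V\circ C$. The spine is \emph{full} if $\Tors H_1(C)\to\Tors H_1(W)$ is onto.

Full spines exist. For each of a finite set of generators of $\Tors H_1(W)$, take a loop
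representing it and a connected surface whose boundary wraps around the loop a non-zero
number of times. Join these by arcs to one point of $Y_0$. The resulting complex has
$H_2=0$, and in general position its map to $W$ only identifies finitely many pairs of
points, which does not change $H_2$.

For any spine we have $H_2(C,Y_0)=0$. By duality and excision, $H^2(C,N)=0$ and
$H_2(W,V)\cong H^2(C,Y_0)$ is finite. Consequently:
\begin{enumerate}
\item[(S1)] a class $K$ on $W$ is determined by $K|V$;
\item[(S2)] a spin$^c$ structure on $C$ is determined by its restriction to $N$;
\item[(S3)] if the spine is full, $\ft\in\Spc(W)$ is determined by $[\ft]$ and $\ft|N$.
\end{enumerate}
For (S3), use (S2) and the fact that $\Tors H^2(W)$ injects into $H^2(C)$. For $K$
characteristic on $W$ and $\fs\in\Spc(N)$, put
$$
 G_C(K,\fs)=\Is(V;K)\,\pi_\fs\,\Is(C).
$$
By (S1) and corollary~\ref{cor:comp}, $\sum_\fs G_C(K,\fs)=\Is(W;K)$. If
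$\pi_{\fs_1}G_C(K,\fs)\,\pi_{\fs_0}\neq0$, then step 2 gives spin$^c$ structures on $C$
and $V$ which agree on $N$. Gluing them, we find $\ft\in\Spc(W)$ with $[\ft]=K$ and with
restrictions $\fs_0,\fs,\fs_1$ to $Y_0,N,Y_1$. Now choose a full spine and define
$$
 \Is(W,\ft)=G_C([\ft],\ft|N).
$$
Properties (a) and (b) follow from (S3) and the remarks just made. Only finitely many
of these maps are non-zero, because $V$ has finitely many basic classes and
$\Tors H^2(W)$ is finite.

\step{4} The maps $\Is(W,\ft)$ do not depend on the full spine. For every spine, full or
not,
\begin{equation}
\label{eqn:spine}
 G_C(K,\fs)=\sum_{[\ft]=K,\ \ft|N=\fs}\Is(W,\ft).
\end{equation}

Let $\Gamma$ be any spine and $\Gamma_1$ a full one. After a small isotopy they meet in a
finite set, and then $\Gamma'=\Gamma\cup\Gamma_1$ is a full spine. Write $W=V'\circ C'$ for
its decomposition, with middle level $N'$ and with $C'=X\circ C$. We have
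$H_2(C',C)=0$, so $H_2(V,V')\cong H^2(C',C)$ is finite, and
$\Is(V;K)=\Is(V';K)\,\Is(X)$ by corollary~\ref{cor:comp}. Put
$$
 G(K,\fs,\fs')=\Is(V';K)\,\pi_{\fs'}\,\Is(X)\,\pi_\fs\,\Is(C).
$$
Summing over $\fs'$ gives $G_C(K,\fs)$, and summing over $\fs$ gives $G_{C'}(K,\fs')$.

By step 2, $G(K,\fs,\fs')$ vanishes unless some $\ft$ with $[\ft]=K$ restricts to $\fs$ and
$\fs'$. By (S3) such a $\ft$, and hence $\fs$, is determined by $K$ and $\fs'$. So
$G([\ft],\ft|N,\ft|N')=G_{C'}([\ft],\ft|N')$, and all other terms vanish. This
proves~\eqref{eqn:spine} with the maps on the right defined by $\Gamma'$. If $\Gamma$ is
full, the sum has a single term, so $\Gamma$ and $\Gamma'$ define the same maps. By
symmetry so do $\Gamma_1$ and $\Gamma'$.

\step{5} The composition law (c).

Let $Y$ be the level between $W'$ and $W''$. By (a) we may assume that
$\ft'|Y=\ft''|Y$. Choose full spines $\Gamma'\subset W'$ and $\Gamma''\subset W''$, the
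second meeting $Y$ in one point. Write $W'=V'\circ C'$ and $W''=V''\circ C''$, with middle
levels $N'$ and $N''$. Put $X=C''\circ W'$, so that $X\simeq W'\vee\Gamma''$. There is a
unique $\fu\in\Spc(X)$ which restricts to $\ft'$ on $W'$ and to $\ft''|C''$ on $C''$. We
claim that
\begin{equation}
\label{eqn:claim}
 \pi_{\ft''|N''}\,\Is(C'')\,\Is(W',\ft')=\Is(X,\fu).
\end{equation}

Indeed $H_2(C''\circ V')=H_2(V')$, so
$\Is(C'')\,\Is(V';[\ft'])=\Is(C''\circ V';[\fu])$. Regard $\Gamma'$ as a spine in $X$.
By~\eqref{eqn:spine} and (a), the left side of~\eqref{eqn:claim} is the sum of the maps
$\Is(X,\fv)$ with
$$
 [\fv]=[\fu],\qquad \fv|N'=\ft'|N',\qquad \fv|N''=\ft''|N''.
$$
The first two conditions give $\fv|W'=\ft'$ by (S3), and the third gives
$\fv|C''=\ft''|C''$ by (S2). So $\fv=\fu$, as claimed.

Next join $\Gamma''$ to $Y_0$ by an arc in $W'$ which misses $\Gamma'$ and the base arc.
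The union $\Gamma$ of $\Gamma'$, this arc and $\Gamma''$ is a spine in $W$ and a full spine
in $X$. Let $C\subset X$ be its neighbourhood, with outgoing end $N$, and write
$X=X_1\circ C$. By~\eqref{eqn:claim},
$$
 \Is(W'',\ft'')\,\Is(W',\ft')=\Is(V'';[\ft''])\,\Is(X_1;[\fu])\,\pi_{\fu|N}\,\Is(C).
$$
Expand the first two factors on the right by corollary~\ref{cor:comp}. By step 2, only
those classes on $V''\circ X_1$ which extend to characteristic classes on $W$ contribute.
So by~\eqref{eqn:spine} we obtain the sum of the maps $\Is(W,\ft)$ with
$$
 \ft|N=\fu|N,\qquad [\ft]|X_1=[\fu]|X_1,\qquad [\ft]|V''=[\ft'']|V''.
$$
By (S1) and (S3), the first two conditions say that $\ft|X=\fu$. Given this, the third says
that $\ft|W''=\ft''$. Together they are equivalent to $\ft|W'=\ft'$ and $\ft|W''=\ft''$.
This proves (c).

\step{6} Uniqueness and the remaining assertions.

Suppose that another assignment satisfies (a), (b) and (c). For torsion-free $A$, (b) forces
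its map for $\ft$ to be $\Is(A;[\ft])$. By (a), its summands contain those of step 1, and so
they are equal to them. Applying (b) and (c) to $W=V\circ C$ for a full spine, and using (S1)
and (S3), shows that its map for $(W,\ft)$ is $G_C([\ft],\ft|N)$.

The map $D_W(h^m)$ has degree $d-2m$ modulo $4$, where $d$ is the degree of $\Is(W)$. So every
$\Is(W;K)$ has the parity of $d$, the summands are $\ZZ/2$-graded, and every $\Is(W,\ft)$ has
the parity of $d$. Let $\sigma$ act by $(\sqrt{-1})^{k}$ in degree $k$. Then
$\sigma D_W(e^h)\sigma^{-1}$ is a non-zero multiple of $D_W(e^{-h})$. Hence $\sigma$ carries
the image of $\Is(A;K)$ onto that of $\Is(A;-K)$, and $\Is(Y,w;\fs)$ onto
$\Is(Y,w;\bar\fs)$.

Finally let $\Sg\subset W$ be as in~\eqref{eqn:adj}. Let $W'$ be a neighbourhood of the union
of $Y_0$, $\Sg$ and an arc joining them, and write $W=W''\circ W'$. Since $\Sg^2\neq0$, the
group $H^1(W')$ maps onto the first cohomology of the middle level. So the sum in (c) has one
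term, and $\Is(W,\ft)$ factors through $\Is(W',\ft|W')$. The empty spine is full in $W'$, so
this last map is $\Is(W';[\ft])\,\pi_{\ft|Y_0}$. It vanishes unless $[\ft]$
satisfies~\eqref{eqn:adj}. \hfill$\Box$

\section{Euler characteristics and change of bundle}
\label{sec:euler}

Write $\chi(Y,w;\fs)$ for the Euler characteristic of $\Is(Y,w;\fs)$. We shall reduce
theorem~\ref{thm:euler}(a) to two special cases.

\begin{lem}
\label{lem:torus}
If $Y$ contains a torus on which $w$ is odd, then $\chi(Y,w;\fs)=0$ for all $\fs$.
\end{lem}

\begin{proof}
For any pair, let $\Phi$ be the endomorphism of $\Is(Y,w)$ induced by the cobordism
$$
 Y\#T^3\longrightarrow Y\sqcup T^3\longrightarrow Y\#T^3
$$
which consists of a $3$-handle followed by a $1$-handle. This is the product cobordism,
surgered along the sphere of the connected sum. The surgery lowers the Euler characteristic
by $2$ and preserves the signature, so $\Phi$ has odd degree. In any cobordism of pairs the
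sphere can be slid along the base arc, so $\Phi D_W(e^h)=\pm D_W(e^h)\Phi$. Hence $\Phi$
commutes up to sign with every $\Is(W;K)$, and it preserves each $\Is(Y,w;\fs)$.

Under our hypothesis $Y\sqcup T^3$ is admissible. Up to a non-zero constant $\Phi=\iota\rho$,
where
$$
 \Is(Y,w)\xrightarrow{\ \rho\ }I_+(Y)\otimes I_+(T^3)\xrightarrow{\ \iota\ }\Is(Y,w)
$$
are the maps of the two handles. The cobordism for $\rho\iota$ is a connected sum of two
admissible cobordisms, so $\rho\iota=0$ by the usual dimension count. Thus $\Phi^2=0$.

Attaching the $1$-handle commutes with excision along the two tori. So $\iota$, followed by an
excision map, equals the isomorphism of proposition~\ref{prop:facts}(iv) followed by the map of
the $1$-handle cobordism $Y\to Y\#(S^1\times S^2)$. That $1$-handle can be cancelled by a
$2$-handle, so its map is injective. Hence $\iota$ is injective. Reversing the cobordisms shows
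that $\rho$ is surjective. By proposition~\ref{prop:facts}(iii), the rank of $\Phi$ is half the
dimension of $\Is(Y,w)$. So $\Phi$ is an acyclic differential of odd degree on $\Is(Y,w)$, and
therefore on each summand.
\end{proof}

Let $L_n$ denote the result of $n$ surgery on the unknot.

\begin{lem}
\label{lem:lens}
For $n\neq0$ and any bundle $w$ on $Y\#L_n$, the number $\chi(Y\#L_n,w;\fs\#\fs')$ does not
depend on $\fs'\in\Spc(L_n)$.
\end{lem}

\begin{proof}
Put $k=|n|$ and $W=([0,1]\times Y)\#k\CPb$. Let $S\subset W$ be a sphere in the class
$E_1+\dots+E_k$. Join a neighbourhood of $S$ to the incoming end if $n<0$, and to the outgoing
end if $n>0$. This gives $W=W''\circ W'$ with middle level $Y\#L_n$. The bundle $w$ extends to
$W$ as the sum of $w|Y$ and a multiple of $E_1$.

Let $\ft\in\Spc(W)$ restrict to $\fs$ on $Y$ and have $[\ft](E_i)=\pm1$ for all $i$. The empty
spine is full in $W$. By theorem~\ref{thm:blowup} and theorem~\ref{thm:main}(b),
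$\Is(W,\ft)=\pm2^{-k}\pi_\fs$. Since $\ft$ is determined by its restrictions to $W'$ and $W''$,
the composition law shows that $\Is(W',\ft|W')$ embeds $\Is(Y,w;\fs)$ in
$\Is(Y\#L_n,w;\fs\#\ft|L_n)$. The number $[\ft](S)$ takes all the values $-k,-k+2,\dots,k$, so
all $k$ spin$^c$ structures on $L_n$ occur.

The triangles for the unknot give $\dim\Is(Y\#L_n,w)\leq k\dim\Is(Y,w)$, by induction on $k$. So
all these embeddings are isomorphisms. They all have the parity of $\Is(W')$, and the lemma
follows.
\end{proof}

\proofof{thm:euler}
For a character $a$ of $H_1(Y)=H^2(Y)$, put
$$
 Z(Y,w,a)=\sum_\fs\chi(Y,w;\fs)\,a(\fs-\fs_0).
$$
Whether this vanishes does not depend on the base point $\fs_0\in\Spc(Y)$. Steps 1 to 3 show that
it vanishes whenever $a$ has finite order $m>1$.

\step{1} Let $J\subset Y$ be a knot with exterior $M$, and let $a$ be a character of $H_1(M)$ which
is trivial on $H_1(\partial M)$. If $Z$ vanishes for two of the pairs in an exact triangle for $J$,
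then it vanishes for the third.

Each of the three cobordisms contains $[0,1]\times M$. By theorem~\ref{thm:main}(a), the triangle is
a direct sum of exact triangles indexed by $\Spc(M)$. Each of them gives a relation
$\pm\chi\pm\chi\pm\chi=0$, with signs independent of the index. Now $a$ is a character of
$H_1(M,\partial M)=H^2(M)$. Weighting the relations by $a$ and adding them proves the claim.

\step{2} A normal form.

Present $Y$ by integral surgery on a link in $S^3$. Handle slides act on the meridians by elementary
operations. By Euclid's algorithm, we may therefore assume that $a$ is a primitive $m$-th root of
unity $\zeta$ on the meridian of one component $U$, and is $1$ on the other meridians. Then
$a(\gamma)=\zeta^{\lk(\gamma,U)}$. Since $a$ is trivial on the surgery curves, $m$ divides the framing
$n$ of $U$ and the linking number of $U$ with every other component. If $n=0$, blow up along a circle
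linking $U$ $m$ times, so that $n\neq0$. Then unknot $U$ by blowing up along crossing circles which
have linking number zero with it.

Call a diagram $(U,J_1,\dots,J_r)$ \emph{normal} if $U$ is an unknot with framing $n\neq0$, and $m$
divides $n$ and all the $\lk(U,J_i)$. Every normal diagram defines a manifold with the character
$\zeta^{\lk(\cdot,U)}$, and we have shown that $(Y,a)$ arises in this way.

\step{3} $Z$ vanishes for every normal diagram and every bundle.

We use induction on $r$. The case $r=0$ follows from lemma~\ref{lem:lens}. Let $r\geq1$ and $J=J_r$. By
step 1, the claim for a diagram follows from the claim for the diagram obtained by any of the next three
moves.
\begin{itemize}
\item Change the framing of $J$ by one. The third manifold in the triangle is given by erasing $J$, so the
inductive hypothesis applies to it.
\item Change a crossing of $J$ with some $J_i$, $i<r$, by $\pm1$ surgery on a small circle $O$ around the
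two strands. The third manifold is the $0$ surgery on $O$. Slide $J$ over $J_i$ so that $O$ becomes a
$0$-framed meridian of $J_i$, and erase $O$ and $J_i$. This leaves a normal diagram with $r-1$ knots
besides $U$.
\item Change a crossing of $J$ with itself, by $\pm1$ surgery on a crossing circle $O$ with
$\lk(O,J)=0$. Then $O$ bounds a punctured torus in the complement of the link. So the $0$ surgery on $O$
contains a torus which meets the core of the surgery once. Choose the version of the triangle in which the
bundle is odd on this torus, and apply lemma~\ref{lem:torus}.
\end{itemize}

Let $\ell=\lk(J,U)$. If $\ell=n$, first slide $J$ over $U$ to make $\ell=0$. So we may assume $\ell\neq n$.
The complement of $U$ is a solid torus, so $J$ is homotopic in it to the push-off of $U$ with linking number
$\ell$. By the moves above, we may assume that $J$ is this push-off and has framing $\ell$. Sliding $U$ over
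$J$ now turns $U$ into a split unknot with framing $n-\ell\neq0$. Thus $Y=Y'\#L_{n-\ell}$, and $a$ takes the
value $\zeta\neq1$ on a generator of $H_1(L_{n-\ell})$. By lemma~\ref{lem:lens}, $Z=0$.

\step{4} Proof of (a).

The function $\fs\mapsto\chi(Y,w;\fs)$ has finite support, and its Fourier transform vanishes on all
non-trivial characters of finite order. If $b_1(Y)>0$, these are dense among the unitary characters, so the
function is zero. If $b_1(Y)=0$, the function is constant, and it equals $1$ by
proposition~\ref{prop:facts}(i).

\step{5} Proof of (b).

Let $b_1(Y)=0$ and let $w,w'$ be two bundles on $Y$. Take $A$ and $B$ for $(Y,w)$ as in
lemma~\ref{lem:probes}, with $H_1(A)=H_1(B)=0$, and put $W=B\circ A$. Then $b_1(W)=0$ and
$H_2(W;\QQ)=H_2(A;\QQ)\oplus H_2(B;\QQ)$. Consider the block matrix with entries
$$
 \Is(B;[\ft_B])\,\Is(A;[\ft_A]),\qquad \ft_A|Y=\ft_B|Y=\fs .
$$
The maps $\Is(A;[\ft_A])$ are jointly onto $\Is(Y,w;\fs)$, and the maps $\Is(B;[\ft_B])$ are jointly injective
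on it. So the rank of this matrix is $\dim\Is(Y,w;\fs)$. By corollary~\ref{cor:comp}, each entry is
$\Is(W;K)$ for the unique $K$ extending $[\ft_A]$ and $[\ft_B]$.

A $1$-cycle dual to $w'-w$ bounds in $A$ and in $B$. The two surfaces form a class $\alpha\in H_2(W;\ZZ)$, and
adding its dual to the bundle on $W$ changes the bundle on $Y$ to $w'$. Write $\alpha=\alpha_A+\alpha_B$ over
$\QQ$. By proposition~\ref{prop:facts}(v), this change multiplies each entry by a fixed non-zero constant times
$$
 \exp\Big(\tfrac{\pi\sqrt{-1}}2\,[\ft_A](\alpha_A)\Big)\,
 \exp\Big(\tfrac{\pi\sqrt{-1}}2\,[\ft_B](\alpha_B)\Big).
$$
This rescales rows and columns, so the rank is unchanged. The new matrix factors through $\Is(Y,w';\fs)$. Hence
$\dim\Is(Y,w;\fs)\leq\dim\Is(Y,w';\fs)$, and exchanging $w$ and $w'$ gives equality. \hfill$\Box$

\begin{cor}
Let $Y$ be a rational homology sphere. Then $\dim\Is(Y,w)=|H_1(Y)|$ for one bundle $w$ if and only if
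$\Is(Y,w';\fs)$ is one-dimensional for every bundle $w'$ and every $\fs\in\Spc(Y)$. \hfill$\Box$
\end{cor}

\end{document}
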